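\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage[a4paper,scale={0.72},marginratio={1:1}]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\title[Increasing subsequences of random walks]{On the longest increasing subsequence\\ of free and conditioned random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

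\begin{abstract}
We study the longest weakly increasing subsequence in the first $n$ steps of a centered random walk with finite variance. Its length has exact order $\sqrt n\,(\log n)^{3/2}$ for integer valued steps, and $\sqrt n\,(\log n)^{3/4}$ for steps with a bounded density. This answers a question of Angel, Balka and Peres, and disproves the conjectured order $\sqrt n\log n$. As an application, we obtain the same orders for bridges, meanders and excursions.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about increasing subsequences of centered random walks with finite variance.

\smallskip

In Section~\ref{sec:lis} we determine the length of the longest one \emph{up to constant factors}. It exceeds $\sqrt n$ by a power of $\log n$, and the power is not the same for discrete and for continuous steps. The best previous upper bound was $n^{1/2+o(1)}$, see \cite{ABP}.

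\smallskip

In Section~\ref{sec:cond} we extend the result to walks \emph{conditioned to stay positive or to return to zero}.

\smallskip

Section~\ref{sec:wall} develops the main tool, and the proofs occupy Sections~\ref{sec:up}, \ref{sec:low}, \ref{sec:prcond}.

\smallskip

We view an increasing subsequence as the set of contacts between the walk and a rising wall, and we apply to it two devices that have analogues in Caravenna's work on pinning models \cite{Car}. The first is to pass to a submartingale, built from the distance to a level, and to remove the maximum by Doob's inequality. Here the level moves. The second is to cut the path at regeneration epochs \emph{about which nothing is assumed}, and to control each piece by a bound that adds up over the pieces.

\section{Increasing subsequences of random walks}\label{sec:lis}

Let $S_n:=X_1+\dots+X_n$ be a real random walk with i.i.d.\ steps and $S_0:=0$. We always suppose that $\E[X_1]=0$ and $\sigma^2:=\E[X_1^2]\in(0,\infty)$. We set $M_n:=\max_{i\le n}|S_i|$ and
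\[
I_n:=\max\big\{m:\ S_{i_1}\le\dots\le S_{i_m}\ \text{ for some }0\le i_1<\dots<i_m\le n\big\}.
\]
The word ``increasing'' is always meant in this weak sense.

\begin{assumption}\label{ass}
We are in one of two cases, to each of which we attach an exponent $\alpha$.
\begin{itemize}
\item \emph{Discrete case, $\alpha:=3/2$.} The support of $X_1$ lies in $\Z$ and generates it.
\item \emph{Continuous case, $\alpha:=3/4$.} $X_1$ has a density, and some $S_m$ has a bounded density.
\end{itemize}
\end{assumption}

\begin{theorem}\label{th:main}
Under Assumption~\ref{ass} there are $c,C\in(0,\infty)$ such that, for all $n\ge2$,
\[
c\,\sqrt n\,(\log n)^\alpha\le \E[I_n]\le C\,\sqrt n\,(\log n)^\alpha .
\]
\end{theorem}

Since $I_n\le n+1$ and $\E[M_n]\le2\sigma\sqrt n$, this follows from the next two results.

\begin{theorem}\label{th:up}
Under Assumption~\ref{ass}, for every $A>0$ there is $C<\infty$ such that
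\begin{equation}\label{eq:up}
\P\big(I_n>C(\log n)^\alpha(\sqrt n+M_n)\big)\le n^{-A}\qquad\forall n\ge2 .
\end{equation}
With $\alpha=3/2$, this holds for every centered walk with finite variance.
\end{theorem}

\begin{theorem}\label{th:low}
Under Assumption~\ref{ass},
\[
\lim_{c\downarrow0}\ \limsup_{n\to\infty}\ \P\big(I_n<c\,\sqrt n\,(\log n)^\alpha\big)=0 .
\]
\end{theorem}

Both proofs estimate the \emph{cost} of an increasing subsequence, that is the local time which the walk spends along a reference wall before the subsequence is complete. For Theorem~\ref{th:up} we cut the subsequence into pieces and show, by \emph{chaining}, that no choice of the cuts saves much cost. For Theorem~\ref{th:low} we run two nearby strategies at each scale and keep the one that finishes first.

\begin{remark}
Angel, Balka and Peres \cite{ABP} proved that $c\sqrt n\le\E[I_n]\le n^{1/2+o(1)}$, and that $\E[I_n]\ge c\sqrt n\log n$ for the simple random walk. They asked whether a power of $\log n$ suffices in the upper bound. Simulations led to the conjecture that the order is $\sqrt n\log n$ whenever the variance is finite \cite{Men,MSH}. Theorem~\ref{th:main} shows that this is too small in the discrete case and too large in the continuous case. For very heavy tails even the power of $n$ changes \cite{PP}.
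\end{remark}

\begin{remark}
Here is a heuristic for the exponents, which the proofs do not use. Suppose that a rising wall has $\lambda\sqrt n$ contacts. By Tanaka's formula this number is essentially a stochastic integral over the region below the wall, which resembles the white noise below a monotone curve of slope $\lambda$. The theory of up-right matchings \cite{Sho,LS} suggests that the best curve achieves $\sqrt{\lambda n}\,(\log n)^{3/4}$, whence $\lambda\approx(\log n)^{3/2}$. In the continuous case, $\lambda$ visits to a unit interval contain only about $\sqrt\lambda$ increasing terms.

We borrow from that theory the use of thin perturbations in the lower bound, and of chaining with orthogonality between scales in the upper bound (see also \cite{Tal}). Trading the noise against an energy, so that each scale costs a fixed amount, is an idea found in \cite{OPW}. Multiscale decompositions of the range of the walk appear in \cite{ABP}.
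\end{remark}

\section{Bridges, meanders and excursions}\label{sec:cond}

Let $\P_n^{\rm bri}$, $\P_n^{\rm mea}$ and $\P_n^{\rm exc}$ be the laws of $(S_0,\dots,S_n)$ conditioned respectively on
\[
\{S_n=0\},\qquad\{S_1>0,\dots,S_n>0\},\qquad\{S_1>0,\dots,S_{n-1}>0,\,S_n=0\}.
\]
In the continuous case the conditioning on $S_n=0$ is defined through densities. In the discrete case we suppose here that $\P(S_n=0)>0$ for large $n$. We only consider $n$ large enough for the three laws to be defined.

\begin{theorem}\label{th:cond}
Let Assumption~\ref{ass} hold and set $\hat I_n:=I_n/(\sqrt n\,(\log n)^\alpha)$. Under each of $\P_n^{\rm bri}$, $\P_n^{\rm mea}$, $\P_n^{\rm exc}$, the sequence $\hat I_n^{\,2}$ is uniformly integrable and the sequence $1/\hat I_n$ is tight. In particular, the mean of $I_n$ has order $\sqrt n\,(\log n)^\alpha$.
\end{theorem}

The proof, in Section~\ref{sec:prcond}, combines Theorems~\ref{th:up} and~\ref{th:low} with the integrability result of \cite{Car}.

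\section{Local time along a wall}\label{sec:wall}

We write $(\F_i)$ for the filtration of the walk and $\P_x$ for its law started at $x$. From now on, $c,C\in(0,\infty)$ depend only on the law of $X_1$ and may change from line to line. In particular, no estimate depends on the starting point.

\subsection{Gauges}

A \emph{gauge} is a Lipschitz function $\varphi:\R\to\R$ such that
\[
\kappa(x):=\E[\varphi(x+X_1)]-\varphi(x)
\]
is nonnegative on $\R$ and at least $1$ on $[-1,1]$. Then $\kappa$ is bounded and $\varphi(S_i)$ is a submartingale.

\begin{lemma}\label{lem:gauge}
{\rm(i)} If $\E|X_1|\ge3$, then $\varphi(x)=|x|$ is a gauge.

{\rm(ii)} Under Assumption~\ref{ass} there is a gauge such that $\kappa\le\ind_{[-2,2]}$ and $\varphi'(x)\to\pm\mathsf m$ as $x\to\pm\infty$, for some $\mathsf m>0$.
\end{lemma}

\begin{proof}
Let $\rho(x):=\E|x+X_1|-|x|$. Then $\rho\ge0$ and $\rho(x)\ge\E|X_1|-2|x|$, which gives (i).

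For $x\ge0$ we have $\rho(\pm x)=2\,\E[(X_1^\mp-x)^+]$, so $\rho$ is monotone on each half-line and $\int\rho=\sigma^2$. For (ii) it suffices to find a finite signed measure $\mu$ with $\ind_{[-1,1]}\le\rho*\mu\le\ind_{[-2,2]}$. Indeed $\varphi(x):=\int(|x-z|-|z|)\,\mu(\dd z)$ then has $\kappa=\rho*\mu$ and $\mathsf m=\mu(\R)=\int\kappa/\sigma^2>0$.

We use Wiener's lemma \cite{Kat}: an element of $\ell^1(\Z)$, or of $\R\delta_0+L^1(\R)$, has a convolution inverse in the same space if its Fourier transform is bounded away from zero.

In the discrete case, $(\rho(j))_{j\in\Z}$ has transform $(1-\E[e^{itX_1}])/(1-\cos t)$ for $t\notin2\pi\Z$, and a positive sum. So there is $\mu\in\ell^1(\Z)$ with $\rho*\mu=\ind_{\{-1,0,1\}}$ on $\Z$. We are done because $\rho$ is affine between consecutive integers.

In the continuous case, let $f$ be the density of $X_1$. The measure $\rho-\rho''=\rho+2\delta_0-2f(-\,\cdot\,)$ has transform $2(1+t^2)(1-\E[e^{itX_1}])/t^2$, which equals $\sigma^2$ at $0$, never vanishes and tends to $2$ at infinity. Let $\nu$ be its inverse. Choose a smooth $\kappa$ between the two indicators and set $\mu:=\nu*(\kappa-\kappa'')$.
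\end{proof}

\subsection{Comparing two walls}

Fix a gauge. A \emph{wall} is an adapted real process $g=(g_i)_{i\ge0}$, and the \emph{local time along $g$} is
\[
L_t(g):=\sum_{0\le i<t}\kappa(S_i-g_i).
\]
Two walls $g,g'$ are \emph{$h$-close} if $\sup_i|g_i-g'_i|$ and both total variations are at most $4h$. For such a pair we set
\begin{gather*}
\psi_i(x):=\varphi(x-g_i)-\varphi(x-g_i'),\qquad D_t:=L_t(g)-L_t(g'),\\
Q_t:=\sum_{i<t}|g_i-g'_i|\,\big(\kappa(S_i-g_i)+\kappa(S_i-g'_i)\big).
\end{gather*}

\begin{lemma}\label{lem:mart}
Let $g,g'$ be $h$-close.
\begin{enumerate}
\item[(a)] Let $N$ be the martingale with $N_0=0$ and increments $\E[\psi_i(S_{i+1})|\F_i]-\psi_i(S_{i+1})$. These are bounded by $Ch$, and $|D_t-N_t|\le Ch$ for all $t$. For stopping times $T\le T'$,
\begin{equation}\label{eq:mean}
\E[L_{T'}(g')-L_T(g')\,|\,\F_T]\le\E[L_{T'}(g)-L_T(g)\,|\,\F_T]+Ch .
\end{equation}
\item[(b)] For $0<\theta\le c/h$ there is $Y\ge0$, with $\P(Y>s)\le Ce^{-s}$ for all $s$, such that $|D_t|\le Y/\theta+C\theta Q_t$ for all $t$.
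\end{enumerate}
\end{lemma}

\begin{proof}
We have $|\psi_i|\le C|g_i-g_i'|$ and $\sum_i\|\psi_{i+1}-\psi_i\|_\infty\le Ch$. Moreover
\[
\E[\psi_i(S_{i+1})|\F_i]=\psi_i(S_i)+d_i,\qquad d_i:=D_{i+1}-D_i .
\]
Hence $D_t-N_t=\sum_{i<t}(\psi_i(S_{i+1})-\psi_i(S_i))$, which telescopes up to an error $Ch$. Optional stopping at bounded times and monotone convergence give \eqref{eq:mean}.

If $|\theta|\le c/h$, then $|\theta\psi_i|\le\frac12$, and
\[
W_t:=\prod_{i<t}\frac{1+\theta\psi_i(S_{i+1})}{1+\theta\psi_i(S_i)+\theta d_i}
\]
is a positive martingale with mean one. Telescoping again, we get
\[
\log W_t\ge-C-\sum_{i<t}\log\Big(1+\frac{\theta d_i}{1+\theta\psi_i(S_i)}\Big)\ge-C-\theta D_t-C\theta^2Q_t .
\]
Doob's inequality $\P(\sup_tW_t>e^s)\le e^{-s}$, used for $\theta$ and for $-\theta$, proves (b).
\end{proof}

A \emph{profile} is a nondecreasing function $\Gamma:\R\to\R$. The \emph{wall of $\Gamma$} is defined recursively by $g_i:=\Gamma(L_i(g))$. The \emph{diagonal of $[y,y+h]$ with budget $b\ge0$} is the wall of the profile which equals $y$ on $(-\infty,0)$, equals $y+h$ on $[b,\infty)$, and is affine in between. We set
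\[
\Area(\Gamma,\Gamma'):=\int_0^\infty|\Gamma(x)-\Gamma'(x)|\,\dd x .
\]

\begin{proposition}\label{pr:area}
Let $g,g'$ be $h$-close, where $g$ is the wall of a profile $\Gamma$ of oscillation at most $4h$, and let $0<\theta\le c/h$. There is $Y\ge0$, with $\P(Y>s)\le Ce^{-s}$, for which the following holds path by path. If $t<\infty$, $Z\ge0$, $u\in[0,h]$ and a profile $\Gamma'$ of oscillation at most $4h$ satisfy
\begin{equation}\label{eq:follow}
\Gamma'(L_i(g')-Z)-u\le g_i'\le\Gamma'(L_i(g')+Z)+u\qquad\forall i<t,
\end{equation}
then
\[
D^*:=\max_{i\le t}|D_i|\le\frac Y\theta+C\theta\,\big(\Area(\Gamma,\Gamma')+h(Z+1)+uL_t(g')\big).
\]
\end{proposition}

\begin{proof}
Let $Z':=Z+D^*+\|\kappa\|_\infty$. If $i<t$ and $x$ lies in $[L_i(g),L_{i+1}(g))$ or in $[L_i(g'),L_{i+1}(g'))$, then
\[
|g_i-g_i'|\le|\Gamma(x)-\Gamma'(x)|+\big(\Gamma(x+Z')-\Gamma(x-Z')\big)+\big(\Gamma'(x+Z')-\Gamma'(x-Z')\big)+u .
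\]
Each bracket has integral at most $8hZ'$ over $\R$. We integrate over these intervals, sum over $i$, and use $L_t(g)\le L_t(g')+D^*$. This yields
\[
Q_t\le C\big(\Area(\Gamma,\Gamma')+h(Z+1)+uL_t(g')+hD^*\big).
\]
Now apply Lemma~\ref{lem:mart}(b) with $2\theta$. If $\theta h$ is small, the term containing $D^*$ on the right is at most $D^*/2$ and can be absorbed on the left.
\end{proof}

\section{Proof of Theorem~\ref{th:up}}\label{sec:up}

We treat together the \emph{general case} (any centered walk with finite variance, $\alpha=3/2$) and the continuous case. It is enough to consider large $n$. Rescaling the steps does not affect $I_n$, so we take $\E|X_1|\ge3$ and the gauge $\varphi(x)=|x|$.

In the continuous case we may also suppose that the density $f$ of $X_1$ satisfies
\begin{equation}\label{eq:env}
\sum_{j\in\Z}(1+|j|)\,f_j^*<\infty,\qquad f_j^*:=\sup_{|x-j|\le1}f(x).
\end{equation}
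Indeed, if $S_m$ has a bounded density, then that of $S_{2m}$ is at most $C\,\P(|S_m|\ge|x|/2)$, which satisfies \eqref{eq:env}. Sorting the times by their residue modulo $2m$ splits any increasing subsequence into $2m$ increasing subsequences of walks with step $S_{2m}$.

\step{1} We state the key estimate and deduce the theorem from it.

Let $\vartheta_0,\eta\in(0,1)$ be small constants, and take $n$ large depending on them. Set
\[
k:=\lceil\log_2n\rceil,\qquad\vartheta:=\frac{\vartheta_0}{\sqrt k},\qquad\lambda:=\vartheta^{-3},\qquad p:=\lfloor\tfrac14\log_2k\rfloor,\qquad B:=2^p .
\]
Note that $p\to\infty$ and $B\vartheta\to0$. Each term of a subsequence receives a weight $w$, and the smallest scale is $r_0$, where
\[
(w,r_0):=(1,\tfrac12)\ \text{ (general case)},\qquad(w,r_0):=(\eta\sqrt\lambda,\ \vartheta^{-1/2})\ \text{ (continuous case)}.
\]
In both cases $\lambda/w$ has order $(\log n)^\alpha$, and
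\begin{equation}\label{eq:r0}
w\le\lambda r_0/k .
\end{equation}
Let $r_j:=r_0B^j$, and let $J$ be the largest index with $r_J\le\sqrt n$. For $0\le j\le J$ we put
\[
\theta_j:=\frac{\vartheta}{r_j},\qquad a_j:=\frac18+\frac{jp}{8k}\in\Big[\frac18,\frac14\Big].
\]

A \emph{piece of level $j$} is a pair $(y,q)\in\R\times[-\frac13,1]$. We attach to it:
\begin{itemize}
\item the \emph{row} $R:=[y,y+h]$, where $h:=(1-q)r_j$;
\item the first time $\tau\in[0,\infty]$ such that $(S_i)_{i<\tau}$ contains an increasing subsequence with values in $R$ and total weight at least $q\lambda r_j$;
\item the \emph{threshold} $\beta:=(q^2-a_j)\lambda r_j$;
\item the diagonal $g$ of $R$ with budget $\beta^+$, and the \emph{cost} $\ell:=L_\tau(g)$.
\end{itemize}

\begin{proposition}\label{pr:up}
If $\vartheta_0$ and $\eta$ are small enough, then for large $n$, every piece of level $j\le J$ and every starting point $x$,
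\begin{equation}\label{eq:key}
\E_x\big[e^{\theta_j(\beta-\ell)};\ \tau<\infty\big]\le1 .
\end{equation}
\end{proposition}

Take $j=J$, $r=r_J$ and $q=3/4$, so that $h=r/4$ and $\beta\ge5\lambda r/16$. Since $\theta_J\lambda r=k/\vartheta_0^2$,
\[
\P_x(\tau\le n+1)\le e^{-k/(16\vartheta_0^2)}+\P_x\big(L_{n+1}(g)>\lambda r/4\big).
\]
Let $T\le n+1$ be a stopping time. Comparing $g$ with the constant wall $y$ in \eqref{eq:mean}, we get
\[
\E_x[L_{n+1}(g)-L_T(g)\,|\,\F_T]\le\E_x\big[|S_{n+1}-S_T|\,\big|\,\F_T\big]+Cr\le C\sqrt n .
\]
By Markov's inequality and iteration, $\P_x(L_{n+1}(g)>s\sqrt n)\le Ce^{-cs}$. As $\lambda r/\sqrt n\ge\lambda/B\ge k^{5/4}$, we obtain $\P_x(\tau\le n+1)\le n^{-A-2}$ for small $\vartheta_0$ and large $n$.

Now tile $\R$ by rows of height $h$, and apply this bound at each time $i\le n$ to the row containing $S_i$. With probability at least $1-n^{-A}$, no row contains an increasing subsequence of $(S_i)_{i\le n}$ with $3\lambda h/w$ terms or more. At most $2M_n/h+2$ rows are visited, so $I_n\le6(\lambda/w)(M_n+h)$. This proves \eqref{eq:up}.

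\smallskip

We prove Proposition~\ref{pr:up} by induction on $j$. If $q\le1/3$ then $\beta<0$ and \eqref{eq:key} is trivial, so we let $q>1/3$. Note that $\beta\le q\lambda r_j$.

\step{2} We prove \eqref{eq:key} for $j=0$.

In the general case $h\le1$, so each visit to $R$ adds at least $1$ to $L(g)$. Thus $\ell\ge q\lambda r_0\ge\beta$.

In the continuous case, write $\theta:=\theta_0=\lambda^{-1/2}$ and $L_i:=L_i(g)$. We claim that, for all $s\ge0$ and all Borel sets $H\subseteq R$,
\begin{equation}\label{eq:res}
\E_x\Big[\sum_{i>s}e^{-\theta(L_i-L_s)}\ind_{\{S_i\in H\}}\,\Big|\,\F_s\Big]\le\frac C\theta\,|H| .
\end{equation}
Divide the time after $s$ into successive periods, each ending as soon as $L$ has grown by $1/\theta$ during that period. Fix $z\in R$ and $m\in\Z$. By \eqref{eq:mean} for the constant wall $z-m$, each period contains on average at most $C(1/\theta+h+|m|)\le C(1+|m|)/\theta$ visits to $[z-m-1,z-m+1]$. The exponential factor decays geometrically along the periods, so \eqref{eq:env} gives
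\[
\E_x\Big[\sum_{i\ge s}e^{-\theta(L_i-L_s)}f(z-S_i)\,\Big|\,\F_s\Big]\le\frac C\theta\sum_m(1+|m|)f_m^*\le\frac C\theta .
\]
Integrating over $z\in H$ yields \eqref{eq:res}.

The subsequence must have $m:=\lceil q\lambda r_0/w\rceil\ge r_0/(3\eta\theta)$ terms, and the last $m-1$ occur at positive times. We sum over these times and iterate \eqref{eq:res}. The increasing $(m-1)$-tuples in $R$ have volume $h^{m-1}/(m-1)!$, hence for small $\eta$
\[
\E_x[e^{-\theta\ell};\ \tau<\infty]\le\frac{(Cr_0/\theta)^{m-1}}{(m-1)!}\le(6eC\eta)^{m-1}\le e^{-m}.
\]
Since $\theta\beta\le\theta wm\le m$, we get \eqref{eq:key}.

\step{3} We assume \eqref{eq:key} at level $j-1$, and cut a piece $(y,q)$ of level $j$ into $B$ smaller pieces.

Write $r:=r_j$, $\theta:=\theta_j$ and $u:=r/(Bk)$. We will use the identities
\begin{equation}\label{eq:id}
\theta_{j-1}=B\theta,\qquad1/\theta=\vartheta^2\lambda r .
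\end{equation}
A \emph{route} is a sequence $y=z_0\le\dots\le z_B=y+u\lfloor h/u\rfloor$ with increments in $\{0,u,\dots,ku\}$. There are at most $(k+1)^B$ routes. Each route defines $B$ pieces $(z_{m-1},q_m)$ of level $j-1$, where
\[
q_m:=1-\frac Br\,(z_m-z_{m-1}+2u)\in\Big[-\frac2k,1\Big].
\]
The $m$-th piece has row $[z_{m-1},z_m+2u]$. We run these pieces one after the other, and call $0=\tau_0\le\tau_1\le\dots\le\tau_B$ their completion times. Let $\beta_m$ and $\ell_m$ be their thresholds and costs, and set $b_m:=\beta_m^+$ and $\zeta_m:=\beta_m-\ell_m$. Note that $|\ell_m-b_m|\le|\zeta_m|$.

\emph{If $\tau<\infty$, then $\tau_B\le\tau$ for some route.} To see this, take a subsequence which completes the piece. Draw a monotone staircase from $(0,0)$ to $(qr,h)$, with a horizontal segment of length $w/\lambda$ at height $S_i-y$ for each term $S_i$, until the horizontal length $qr$ is used up. The staircase has length $r$. Cut it into $B$ parts of length $r/B$. Let $y_m$ be the height of the $m$-th cut, with $y_0=0$ and $y_B=h$, and set $z_m:=y+u\lfloor y_m/u\rfloor$. The terms whose segment begins in the $m$-th part lie in $[z_{m-1},z_m+2u]$. By \eqref{eq:r0} we have $w\le\lambda u$, so their total weight is at least
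\[
\lambda\big(r/B-(y_m-y_{m-1})\big)-w\ \ge\ \lambda\big(r/B-(z_m-z_{m-1})-2u\big)=q_m\lambda r_{j-1}.
\]
These terms complete the $m$-th piece, and the claim follows by induction on $m$.

For a given route, let $\bar q$ and $v$ be the mean and the variance of $(q_1,\dots,q_B)$. Then $q-2/k\le\bar q\le q$, and therefore
\begin{equation}\label{eq:gap}
\sum_{m}\beta_m=\lambda r\,(\bar q^{\,2}+v-a_{j-1})\ \ge\ \beta+\lambda r\Big(v+\frac{p-32}{8k}\Big).
\end{equation}

\step{4} We compare the local time along $g$ with that along a route, for all routes at once.

Let $\pi=(\pi^1,\pi^2):[0,1]\to\R^2$ be a polygon with $\pi(0)=0$, velocities in $[0,2]^2$ and $\pi^2(1)\le1-q$. We denote by $\Gamma_\pi$ the right-continuous profile which equals $y$ on $(-\infty,0)$, follows the curve $(\lambda r\pi^1,\,y+r\pi^2)$, and then jumps to $y+h$. Changing first the second coordinate and then the first one, we see that
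\begin{equation}\label{eq:poly}
\begin{split}
\frac{\Area(\Gamma_\pi,\Gamma_{\tilde\pi})}{\lambda r^2}
&\le\int_0^1|\pi^2-\tilde\pi^2|\,\dd\pi^1+\int_0^1|\pi^1-\tilde\pi^1|\,\dd\tilde\pi^2+|\pi^1(1)-\tilde\pi^1(1)|\\
&\le C\big(\|\pi-\tilde\pi\|_{L^1}+|\pi(1)-\tilde\pi(1)|\big).
\end{split}
\end{equation}
The wall $g$ corresponds to $\pi_{-1}(t):=tV$, where $V:=((q^2-a_j)^+,1-q)$. To a route we associate the polygon $\pi$ with velocity
\[
\big((q_m^2-a_{j-1})^+,\ 1-q_m-2/k\big)\qquad\text{on }\ \big[\tfrac{m-1}B,\tfrac mB\big].
\]
Its curve joins the points $(b_1+\dots+b_m,\,z_m)$.

Write the Haar expansion $\pi'-V=\Delta_0+\dots+\Delta_p$. Here $\Delta_i$ is constant on dyadic intervals of length $2^{-i}$ and, for $i\ge1$, has mean zero on those of length $2^{1-i}$. With $\nu_i:=\|\Delta_i\|_{L^2}$, orthogonality gives
\begin{equation}\label{eq:orth}
\sum_{i=0}^p\nu_i^2=\|\pi'-V\|_{L^2}^2\le C(v+\vartheta^2).
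\end{equation}
For $0\le i\le p$, let $\pi_i$ be the polygon which interpolates the values of $\pi$ at the multiples of $2^{-i}$, after rounding both coordinates down to $\vartheta2^{-i}\Z$. Let $g^{(i)}$ be the wall of $\Gamma_{\pi_i}$, so that $g^{(-1)}=g$. Before rounding, $\pi_i-\pi_{i-1}$ is the primitive of $\Delta_i$. So \eqref{eq:poly} gives
\begin{equation}\label{eq:areas}
\Area(\Gamma_{\pi_{i-1}},\Gamma_{\pi_i})\le C\lambda r^2\,2^{-i}(\nu_i+\vartheta),\qquad\Area(\Gamma_{\pi_p},\Gamma_\pi)\le C\lambda r^2\,\vartheta/B .
\end{equation}

The $2^i$ successive velocities of $\pi_i$ lie in $\vartheta\Z^2$. Precede them by a fixed rounding of $V$ to $\vartheta\Z^2$, and let $\vartheta T_i$ be the total variation of the resulting sequence in the $\ell^1$ norm. Set $T_{-1}:=0$. The variation of $\Delta_i$, including its initial value, is at most $C2^i\nu_i$. Also $\sum_{x\in\Z^2}e^{-|x|_1}\le e^2$. Hence
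\begin{equation}\label{eq:entropy}
T_i\le C\,2^i+\frac C\vartheta\sum_{i'\le i}2^{i'}\nu_{i'},\qquad\sum_{\pi_i}e^{-T_i}\le e^{2^{i+1}},
\end{equation}
where the last sum is over the distinct polygons $\pi_i$ that arise from routes.

Apply Proposition~\ref{pr:area} to each possible pair $(g^{(i-1)},g^{(i)})$, with parameter $2^{i+3}\theta$ and $Z=u=0$. This is allowed because $B\theta r=B\vartheta\to0$. Let $Y_i$ be the maximum over these pairs of $Y-2T_{i-1}-2T_i$. By \eqref{eq:entropy},
\begin{equation}\label{eq:Yi}
\E_x[e^{Y_i/2}]\le Ce^{2^{i+2}} .
\end{equation}
We now sum over $i$, using \eqref{eq:id}, \eqref{eq:areas} and \eqref{eq:entropy}. With $\mathcal Y:=\sum_{i=0}^p2^{-i-3}Y_i$, we find for every route
\begin{equation}\label{eq:chain}
\sup_t|L_t(g)-L_t(g^{(p)})|\le\frac{\mathcal Y}\theta+C\lambda r\Big(p\vartheta^2+\vartheta\sum_{i=0}^p\nu_i\Big)\le\frac{\mathcal Y}\theta+\lambda r\,(v+Cp\vartheta^2).
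\end{equation}
The last inequality follows from Cauchy--Schwarz, \eqref{eq:orth} and $C\vartheta\sqrt{pv}\le v+C^2p\vartheta^2$.

Finally, let $g'$ be the wall which coincides on $[\tau_{m-1},\tau_m)$ with the diagonal of the $m$-th piece, and equals $y+h$ from time $\tau_B$ on. It is $r$-close to $g^{(p)}$, and $L_{\tau_B}(g')=\sum_m\ell_m\le\lambda r+\sum_m|\zeta_m|$.

Suppose that $\tau_B<\infty$. At a time $i\in[\tau_{m-1},\tau_m)$, the height $g'_i$ is within $2u$ of that of a point on the $m$-th side of the curve, whose abscissa is within $\sum_{m'}|\ell_{m'}-b_{m'}|$ of $L_i(g')$. So \eqref{eq:follow} holds up to time $\tau_B$ with $\Gamma'=\Gamma_\pi$, $Z=1+\sum_m|\zeta_m|$, and $2u$ in place of $u$. Proposition~\ref{pr:area} with parameter $B\theta$ and \eqref{eq:areas} give a variable $Y^z$, depending on the route $z$, such that
\begin{equation}\label{eq:last}
\Big|L_{\tau_B}(g^{(p)})-\sum_m\ell_m\Big|\le\frac{Y^z}{B\theta}+\delta\sum_m|\zeta_m|+C\lambda r\vartheta^2,\qquad\delta:=CB\vartheta\le\tfrac12 .
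\end{equation}

\step{5} We close the induction. Define
\[
\mathcal W:=\max\Big\{\frac{Y^z}{B\theta}+\sum_m\big(\zeta_m+\delta|\zeta_m|\big):\ z\text{ a route with }\tau_B<\infty\Big\},
\]
with $\max\emptyset=-\infty$. On $\{\tau<\infty\}$ we have $\ell\ge L_{\tau_B}(g)$ for the route found in Step~3. We combine \eqref{eq:gap}, \eqref{eq:chain} and \eqref{eq:last}, and observe that \emph{the variance $v$ cancels}. Since $\theta\lambda r=\vartheta^{-2}=k/\vartheta_0^2$, we obtain
\begin{equation}\label{eq:path}
\theta(\beta-\ell)\le-\frac{p-32}{8\vartheta_0^2}+Cp+\theta\mathcal W+\mathcal Y .
\end{equation}

Note that $\zeta_m+\delta|\zeta_m|$ is one of the two numbers $(1\pm\delta)\zeta_m$. By the strong Markov property, \eqref{eq:key} at level $j-1$ and Jensen's inequality,
\[
\E_x\big[e^{\frac12B\theta(\zeta_m+\delta|\zeta_m|)};\ \tau_m<\infty\,\big|\,\F_{\tau_{m-1}}\big]\le2 .
\]
We multiply these bounds, use Cauchy--Schwarz to include $Y^z$, and sum over the routes:
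\[
\E_x[e^{B\theta\mathcal W/4}]\le C\,2^B(k+1)^B\le k^{2B}.
\]
By Jensen's inequality, $\E_x[e^{2\theta\mathcal W}]\le k^{16}\le e^{Cp}$. By H\"older's inequality and \eqref{eq:Yi},
\[
\E_x[e^{2\mathcal Y}]\le\prod_{i=0}^p\E_x[e^{Y_i/2}]^{2^{-i-1}}\le e^{Cp}.
\]
So \eqref{eq:path} bounds the left side of \eqref{eq:key} by $\exp(Cp-(p-32)/(8\vartheta_0^2))$, with $C$ independent of $\vartheta_0$. This is at most $1$ when $p\ge64$ and $\vartheta_0$ is small.\qed

\section{Proof of Theorem~\ref{th:low}}\label{sec:low}

We use the gauge of Lemma~\ref{lem:gauge}(ii). By recurrence, the walk visits every closed interval of length one infinitely often. Hence $L_\infty(g)=\infty$ a.s.\ for every bounded nondecreasing wall $g$.

The proof involves constants $c_0,c_*\in(0,1)$ and $C_1,C_2\ge1$ that depend only on the walk. After them we choose, in this order, a large even integer $B$, a small $\eta>0$ and a large $\underline\gamma$. Given a large integer $K$, we set $h_j:=KB^j$. For $\gamma\ge\underline\gamma/2$ let
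\[
\eps:=\eta\gamma^{-1/3},\qquad s:=\sqrt{\eps\gamma},\qquad\gamma':=\gamma+c_*s,\qquad\gamma^\pm:=\gamma'(1\pm\eps).
\]
By the choice of $\underline\gamma$, we can take $s$ as large and $\eps$ as small as needed. In particular $\gamma^\pm\in[\gamma/2,2\gamma]$.

Let $(\gamma_j)_{j\ge0}$ be the Markov chain which jumps from $\gamma$ to $\gamma^+$ or $\gamma^-$ with equal probabilities, and stops when it leaves $[\underline\gamma,K^2]$. Set
\[
\Phi(\gamma):=\begin{cases}\lfloor c_0\gamma\rfloor&\text{(discrete case)},\\ \lfloor c_0\sqrt\gamma\rfloor&\text{(continuous case)},\end{cases}\qquad\Phi_j(\gamma):=\E[\Phi(\gamma_j)\,|\,\gamma_0=\gamma].
\]

\step{1} We state the key estimate and deduce the theorem from it.

\begin{proposition}\label{pr:low}
Let $j\ge0$, $h:=h_j$, $y\in\Z$ and $\gamma\ge\underline\gamma/2$. Let $g$ be the diagonal of $[y,y+h]$ with budget $b:=\gamma h$. For every starting point (an integer in the discrete case) there is an a.s.\ finite stopping time $\tau$ with two properties. First, $(S_i)_{i<\tau}$ contains an increasing subsequence with at least $h\Phi_j(\gamma)$ terms in $[y,y+h)$. Second, the cost $\ell:=L_\tau(g)$ satisfies
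\begin{equation}\label{eq:cost}
|\E[\ell]-b|\le C_1h,\qquad\|\ell-b\|_2\le C_2\,sh .
\end{equation}
\end{proposition}

We first estimate $\Phi_K$. Let $V_j:=\gamma_j^{-2/3}$, and let $T$ be the time at which the chain stops. Since $c_*s/\gamma=c_*\sqrt\eta\,\gamma^{-2/3}$ and $\eps^2=\eta^2\gamma^{-2/3}$, a Taylor expansion gives, on $\{T>j\}$,
\[
\E[V_{j+1}\,|\,\gamma_j]\le V_j\big(1-\tfrac12c_*\sqrt\eta\,V_j\big)(1+\eta^2V_j)\le V_j-\epsilon V_j^2,
\]
where $\epsilon:=c_*\sqrt\eta/4$ and $\eta$ is so small that $\eta^2\le\epsilon$. Start from $\gamma_0=8\underline\gamma$. As $V$ is a positive supermartingale, the chain falls below $\underline\gamma$ with probability at most $1/4$. Moreover $u_j:=\E[V_j;T>j]$ satisfies $u_{j+1}\le u_j-\epsilon u_j^2$, so $u_K\le1/(\epsilon K)$. By Markov's inequality, $\gamma_K\ge\min\{K^2,(\epsilon K/4)^{3/2}\}$ with probability at least $1/2$. Therefore $\Phi_K(8\underline\gamma)\ge cK^\alpha$ for large $K$.

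Fix $\delta\in(0,1)$ and let $K$ be the largest integer with $h:=h_K\le\delta^2\sqrt n$. Then $h\ge\delta^2\sqrt n/(2B)$, and $K\ge c\log n$ for large $n$. Take $\tau$ from Proposition~\ref{pr:low}, with $j=K$, $y=0$ and $\gamma=8\underline\gamma$. By \eqref{eq:mean} and \eqref{eq:cost}, the local time along the constant wall $0$ satisfies $\E[L_\tau(0)]\le Ch$. So the submartingale $\varphi(S_{t\wedge\tau})$ has mean at most $Ch$. Since $\varphi(x)\ge c|x|-C$, Doob's inequality and the central limit theorem give, for large $n$,
\[
\P(\tau>n)\le\P(M_\tau\ge\delta\sqrt n)+\P(|S_n|<\delta\sqrt n)\le C\delta .
\]
On $\{\tau\le n\}$ we have $I_n\ge h\Phi_K(8\underline\gamma)\ge c\,\delta^2\sqrt n\,(\log n)^\alpha$. This proves Theorem~\ref{th:low}.

\step{2} We prove Proposition~\ref{pr:low} when $j=0$ or $\gamma\notin[\underline\gamma,K^2]$, in which case $\Phi_j(\gamma)=\Phi(\gamma)$.

We let the walk hit $m:=h\Phi(\gamma)$ targets, at strictly increasing times. In the discrete case every target is $\{y\}$, and we set $\delta:=1$. In the continuous case the targets are the consecutive intervals of length $\delta:=1/\Phi(\gamma)$ that tile $[y,y+h)$. In both cases $m\le c_0\delta b$ and $\delta^2\gamma\ge1$. Let $g'_i$ be the left endpoint of the current target, and let $T$ be the first time after the last hit.

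There is an integer $t_0$ such that, from any point within distance $2$ of $g'_i$, the target is hit within $t_0$ steps with probability at least $c\delta$. This follows from irreducibility in the discrete case, and from the local limit theorem for densities \cite[\S XV.5]{Fel} in the continuous case. As $\kappa\le\ind_{[-2,2]}$, the local time spent on one target is dominated, given the past, by $t_0+1$ times a geometric variable of parameter $c\delta$.

Hence $\E[e^{c'\delta L_T(g')}]\le2^m$ for some $c'>0$ depending only on the walk. If $c_0\le c'/12$, then
\[
\P\big(L_T(g')>b/6+t\big)\le e^{-c'\delta(b/12+t)}\qquad\forall t\ge0 .
\]
Since $\delta b\ge1/\delta$, this gives $\|(L_T(g')-b/6)^+\|_2\le C$. Next, apply Lemma~\ref{lem:mart}(b) with $\theta=c/h$ and $Q_T\le h(L_T(g)+L_T(g'))$. For small $c$ we get $L_T(g)\le3L_T(g')+ChY$.

Let $\tau$ be the first $t\ge T$ with $L_t(g)\ge b$. Then $b\le\ell\le\max\{b+1,L_T(g)\}$, so $\|\ell-b\|_2\le C_1h$ for a constant $C_1$ depending only on the walk. This gives \eqref{eq:cost}, because $s$ is large.

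\step{3} We now let $j\ge1$ and $\gamma\in[\underline\gamma,K^2]$, assume the proposition at level $j-1$, and define two competing routes.

Divide $[y,y+h)$ into $B$ rows of height $h_{j-1}$, and run the stopping times of level $j-1$ in these rows, from bottom to top. Route $+$ uses the parameter $\gamma^+$ in the first $B/2$ rows and $\gamma^-$ in the others. Route $-$ does the opposite. Both routes are driven by the same walk. Each produces an increasing subsequence with at least $\frac h2(\Phi_{j-1}(\gamma^+)+\Phi_{j-1}(\gamma^-))=h\Phi_j(\gamma)$ terms. Call $\tau^\pm$ their completion times, and set $\ell^\pm:=L_{\tau^\pm}(g)$.

For route $\pm$, let $b_m$ and $\ell_m$ be the budget and the cost of the $m$-th row, so that $\sum_mb_m=\gamma'h$. Define
\[
U^\pm:=\max_{m\le B}\Big|\sum_{m'\le m}(\ell_{m'}-b_{m'})\Big| .
\]
By \eqref{eq:cost} at level $j-1$, the strong Markov property and Doob's $L^2$ inequality,
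\begin{equation}\label{eq:U}
\|U^\pm\|_2\le C_1h+\frac{4C_2}{\sqrt B}\,sh\le c_*sh,
\end{equation}
provided $B$ and then $\underline\gamma$ are large enough.

Let $g^\pm$ be the concatenation of the $B$ diagonals, set equal to $y+h$ from time $\tau^\pm$ on. Let $\Gamma^\pm$ be the piecewise affine profile through the points $(b_1+\dots+b_m,\ y+mh/B)$, $0\le m\le B$, extended by constants. Then $g^\pm$ satisfies \eqref{eq:follow} up to time $\tau^\pm$, with $\Gamma'=\Gamma^\pm$, $Z=3U^\pm$ and $u=0$. The area between $\Gamma^\pm$ and the profile of $g$ is at most $2s^2h^2$. Proposition~\ref{pr:area} with $\theta=1/(sh)$ gives
\begin{equation}\label{eq:D}
\|D^\pm\|_2\le C_3\,sh,\qquad D^\pm:=\max_{t\le\tau^\pm}|L_t(g)-L_t(g^\pm)|,
\end{equation}
where $C_3$ depends only on the walk.

Let $N^\pm$ be the martingale of Lemma~\ref{lem:mart}(a) for the pair $(g,g^\pm)$, stopped at $\tau^\pm$. It is bounded in $L^2$ by \eqref{eq:D}, and
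\begin{equation}\label{eq:dec}
\Big|\ell^\pm-\sum_m\ell_m-N_\infty^\pm\Big|\le Ch .
\end{equation}
Together with \eqref{eq:U} and \eqref{eq:D}, this yields
\begin{equation}\label{eq:routes}
\E[\ell^\pm]\le b+c_*sh+Ch,\qquad\|\ell^\pm-b\|_2\le(C_3+2)\,sh .
\end{equation}

\step{4} We show that the two costs differ substantially. Set $N:=N^+-N^-$. We claim that
\begin{equation}\label{eq:gain}
\P\big(\sup\nolimits_t|N_t|\ge c_1sh\big)>\tfrac14,
\end{equation}
for some $c_1\in(0,1)$ depending only on the walk.

Put $d:=\eps h/16$. This is large for large $K$, because $h\ge K$ and $\gamma\le K^2$. Call a time $i$ \emph{separated} if
\[
i<\tau^+\wedge\tau^-\qquad\text{and}\qquad g_i^++2d\le g_i\le g_i^--2d .
\]
Let $G$ be the event that $D^\pm+3U^\pm\le\eps b/100$ for both signs. Since $\eps b=s^2h$, we have $\P(G)\ge1/2$ for large $s$, by \eqref{eq:U} and \eqref{eq:D}.

\emph{On $G$, every $i$ with $x:=L_i(g)\in[b/5,2b/5]$ is separated.} Indeed $\ell^\pm\ge\gamma'h-U^\pm-D^\pm>2b/5$, so $i<\tau^\pm$. Then $g_i^\pm$ lies between the two values of $\Gamma^\pm$ at $x-\eps b/100$ and $x+\eps b/100$. In this range $\Gamma^\pm(x')=y+x'/\gamma^\pm$, whereas $g_i=y+x/\gamma$. Finally $\gamma^+\ge\gamma(1+\eps)$ and $\gamma^-\le\gamma(1-0.9\,\eps)$, which gives $\mp(g_i^\pm-g_i)\ge\eps h/8$.

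At a separated time $i$, the increment $N_{i+1}-N_i$ is the centered version of $\psi(S_{i+1})$, where $\psi(x):=\varphi(x-g_i^+)-\varphi(x-g_i^-)$. Fix $R_0$ such that $X_1$ takes more than one value in $[-R_0,R_0]$. If $|S_i-g_i|\le d$ and $d$ is large, then $\psi'\ge\mathsf m$ on $[S_i-R_0,S_i+R_0]$. Hence, at any separated time,
\begin{equation}\label{eq:var}
\E[(N_{i+1}-N_i)^2\,|\,\F_i]\ge c\,\ind_{\{|S_i-g_i|\le d\}}\ge\frac c5\sum_{z\in\Z,\ |z|\le d-2}\kappa(S_i-g_i-z).
\end{equation}

Let $T$ be the first time with $L_T(g)\ge b/5$. Let $T'$ be the first $i\ge T$ at which $L_i(g)>2b/5$, or $i$ is not separated, or $\max_{t\le i}|N_t|\ge c_1sh$. The increments of $N$ are at most $Ch\le c_1sh$, so $|N_t-N_T|\le3c_1sh$ for $T\le t\le T'$.

Suppose that \eqref{eq:gain} fails. Then with probability at least $1/4$ the event $G$ occurs and $|N|$ stays below $c_1sh$, in which case $L_{T'}(g)-L_T(g)\ge b/5-1$. By \eqref{eq:mean}, for $|z|\le d$ and large $\underline\gamma$,
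\[
\E[L_{T'}(g+z)-L_T(g+z)]\ge\frac b{20}-1-Ch\ge\frac b{25}.
\]
Summing \eqref{eq:var} over $T\le i<T'$, we obtain
\[
9c_1^2s^2h^2\ge\E[(N_{T'}-N_T)^2]\ge c\,d\,b=\frac c{16}\,s^2h^2 .
\]
This is false for small $c_1$, so \eqref{eq:gain} is proved.

\step{5} We keep the faster route. Fix $c_*:=c_1/32$. By \eqref{eq:gain} and Doob's inequality, $\E|N_\infty|\ge c_1sh/4=8c_*sh$. By \eqref{eq:dec} and \eqref{eq:U}, for large $s$,
\[
\E|\ell^+-\ell^-|\ge\E|N_\infty|-\E[U^+]-\E[U^-]-Ch\ge4c_*sh .
\]
At time $\tau^+\wedge\tau^-$ the subsequence is complete, and the cost is $\ell^+\wedge\ell^-$. By \eqref{eq:routes},
\[
\E[\ell^+\wedge\ell^-]=\tfrac12\E[\ell^++\ell^-]-\tfrac12\E|\ell^+-\ell^-|\le b-c_*sh+Ch\le b .
\]
We define $\tau$ by waiting further, until $L(g)$ has grown by at least $b-\E[\ell^+\wedge\ell^-]$. Since $\kappa\le1$, we get
\[
b\le\E[\ell]\le b+1,\qquad\|\ell-b\|_2\le\|\ell^+\wedge\ell^--b\|_2+1\le(2C_3+5)\,sh .
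\]
This is \eqref{eq:cost} with $C_2:=2C_3+5$. As $c_1$ and $C_3$ depend only on the walk, the constants can be chosen in the announced order.\qed

\section{Proof of Theorem~\ref{th:cond}}\label{sec:prcond}

We use three known facts, which hold under the hypotheses of Section~\ref{sec:cond}.
\begin{enumerate}
\item $M_n^2/n$ is uniformly integrable under each of the three laws \cite[Theorem~2.2]{Car}.
\item The law of the first $\lfloor n/2\rfloor$ steps under $\P_n^{\rm bri}$ (resp.\ $\P_n^{\rm exc}$) has a density, bounded uniformly in $n$, with respect to their law under $\P$ (resp.\ $\P_n^{\rm mea}$) \cite[(4.4)]{Car}.
\item The probabilities, or densities, that normalize the three laws are at least $c\,n^{-3/2}$. See \cite[Proposition~4.1 and Theorem~5.1]{CC} and \cite[Section~4]{Car}.
\end{enumerate}

\medskip\noindent\textbf{Upper bound.}
Let $m$ be such that $S_m$ has a bounded density, and $m:=0$ in the discrete case. By (3), under each conditioned law the first $n-m$ steps have a density at most $Cn^{3/2}$ with respect to $\P$. Theorem~\ref{th:up} with $A=5$ then shows that
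\[
I_n\le m+I_{n-m}\le m+C(\log n)^\alpha(\sqrt n+M_n),
\]
outside an event of conditional probability at most $Cn^{-3}$. On that event $I_n\le n+1$. So the uniform integrability of $\hat I_n^{\,2}$ follows from (1).

\medskip\noindent\textbf{Lower bound.}
Raising a step raises every difference $S_j-S_i$, $i<j$, that contains it. Hence $I_{\lfloor n/2\rfloor}$ is a nondecreasing function of $(X_1,\dots,X_n)$, and so is the indicator of $\{S_1>0,\dots,S_n>0\}$. Harris' inequality gives
\[
\P_n^{\rm mea}(I_{\lfloor n/2\rfloor}<x)\le\P(I_{\lfloor n/2\rfloor}<x)\qquad\forall x>0 .
\]
By (2), the same bound holds for $\P_n^{\rm bri}$ and $\P_n^{\rm exc}$, up to a constant factor. Since $I_n\ge I_{\lfloor n/2\rfloor}$, Theorem~\ref{th:low} shows that $1/\hat I_n$ is tight.\qed

\begin{thebibliography}{OPW25}

\bibitem[ABP17]{ABP} O. Angel, R. Balka and Y. Peres,
\textit{Increasing subsequences of random walks},
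Math. Proc. Cambridge Philos. Soc. {\bf 163} (2017), 173--185.

\bibitem[Car18]{Car} F. Caravenna,
\textit{On the maximum of conditioned random walks and tightness for pinning models},
Electron. Commun. Probab. {\bf 23} (2018). Numbering refers to the arXiv version.

\bibitem[CC13]{CC} F. Caravenna and L. Chaumont,
\textit{An invariance principle for random walk bridges conditioned to stay positive},
Electron. J. Probab. {\bf 18} (2013), no. 60, 1--32.

\bibitem[Fel71]{Fel} W. Feller,
\textit{An introduction to probability theory and its applications}, Vol. II,
second edition, Wiley (1971).

\bibitem[Kat04]{Kat} Y. Katznelson,
\textit{An introduction to harmonic analysis},
third edition, Cambridge University Press (2004).

\bibitem[LS89]{LS} T. Leighton and P. Shor,
\textit{Tight bounds for minimax grid matching with applications to the average case analysis of algorithms},
Combinatorica {\bf 9} (1989), 161--187.

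\bibitem[Men17]{Men} J. R. G. Mendon\c{c}a,
\textit{Empirical scaling of the length of the longest increasing subsequences of random walks},
J. Phys. A {\bf 50} (2017), 08LT02.

\bibitem[MSH20]{MSH} J. R. G. Mendon\c{c}a, H. Schawe and A. K. Hartmann,
\textit{Asymptotic behavior of the length of the longest increasing subsequences of random walks},
Phys. Rev. E {\bf 101} (2020), 032102.

\bibitem[OPW25]{OPW} F. Otto, M. Palmieri and C. Wagner,
\textit{On minimizing curves in a Brownian potential},
preprint (2025).

\bibitem[PP17]{PP} R. Pemantle and Y. Peres,
\textit{Non-universality for longest increasing subsequence of a random walk},
ALEA Lat. Am. J. Probab. Math. Stat. {\bf 14} (2017), 327--336.

\bibitem[Sho86]{Sho} P. W. Shor,
\textit{The average-case analysis of some on-line algorithms for bin packing},
Combinatorica {\bf 6} (1986), 179--200.

\bibitem[Tal14]{Tal} M. Talagrand,
\textit{Upper and lower bounds for stochastic processes},
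Springer (2014).

\end{thebibliography}
\end{document}
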